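\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate,hyperref}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\F{\mathbf{F}}
\def\T{\mathbf{T}}
\def\PP{\mathbf{P}}
\def\Gm{\mathbf{G}_m}
\def\OL{\mathcal{O}}
\def\CG{\mathcal{G}}
\def\CZ{\mathcal{Z}}
\def\m{\mathfrak{m}}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\rr{\mathfrak{r}}
\def\g{\mathfrak{g}}
\def\bb{\mathfrak{b}}
\def\aug{\mathfrak{a}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\SO{\mathrm{SO}}
\def\eps{\epsilon}
\def\rhobar{\overline{\rho}}
\def\Qbar{\overline{\Q}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Frob}{Frob}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
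\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The number of generators of $K_{4n}(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $p$-rank of $K_{4n}(\Z)$ is at most $6\log_2 n+O(1)$, uniformly over all
primes $p$ not dividing the Euler number $E_{4n}$. The Euler number may be replaced by the
corresponding $L$-value of any imaginary quadratic field. The reason is that $p$-rank $r$ forces
at least $2^r-1$ cusp forms of level one on $\GL_3$ over that field to be Eisenstein modulo~$p$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $n$ be a positive integer. The group $K_{4n}(\Z)$ is finite of odd order, and for each odd
prime $p$ the theorem of Rost and Voevodsky gives an isomorphism
\begin{equation}\label{eq:QL}
K_{4n}(\Z)/p\simeq H^2(\Z[1/p],\F_p(2n+1))
\end{equation}
(see Chapter~VI of~\cite{Weibel}). These groups are conjectured to be trivial, and their vanishing
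for all $n$ is equivalent to Vandiver's conjecture~\cite{Kurihara}. The vanishing is known for
$n=1$ and $n=2$ (see~\cite{Rognes,DEKM}).

For a fixed prime $p$, the dimension of~(\ref{eq:QL}) is periodic in $n$. The difficulty in
bounding $K_{4n}(\Z)$ is therefore one of uniformity in $p$. The order of $K_{4n+2}(\Z)$ can be read
off from a Bernoulli number, but the zeta value attached to $K_{4n}(\Z)$ involves a regulator.
The known general estimates come instead from Voronoi reduction theory. They are due to
Soul\'e~\cite{SouleV,SouleB}, with improvements in~\cite{BEH,dlT}, and the bounds they give for the
number of generators of $K_{4n}(\Z)$ are at least exponential in $n$. Our result is a logarithmic
bound.

\begin{theorem}\label{theorem:one}
Let $L$ be an imaginary quadratic field with quadratic character $\delta$. There is a constant $C_L$
such that
$$\dim_{\F_p}K_{4n}(\Z)/p\le 6\log_2 n+C_L$$
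for every $n\ge1$ and every prime $p$ not dividing the numerator of $L(-4n,\delta)$.
\end{theorem}

For $L=\Q(i)$, the $L$-value is half the Euler number $E_{4n}$. The hypothesis then holds, in
particular, for every $p>(4n)!$. Since one may vary $L$, we obtain:

\begin{corr}\label{corr:gen}
Fix finitely many odd quadratic characters $\delta_1,\ldots,\delta_m$, and let $g_n$ be the greatest
common divisor of the numerators of the $L(-4n,\delta_i)$. Then $K_{4n}(\Z)[1/g_n]$ can be generated
by $6\log_2n+O(1)$ elements.
\end{corr}

These statements fall short of the conjecture in two ways. They bound the rank but do not show
that it is zero, and they say nothing about a prime dividing $L(-4n,\delta)$ for every $\delta$.
We do not know how to exclude such primes (see Remark~\ref{remark:hyp}).

\medskip

Let $\eps$ be the $p$-adic cyclotomic character and $\omega$ its reduction, and fix
$\iota:\Qbar_p\simeq\mathbf{C}$. For a regular algebraic, conjugate self-dual, cuspidal
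automorphic representation $\pi$ of $\GL_3$ over a CM field, write
$\rho_\pi=r_\iota(\pi)\otimes\eps$, so that $\rho_\pi^c\simeq\rho_\pi^\vee$.
Theorem~\ref{theorem:one} comes from comparing the total number of such $\pi$ with the following
lower bound.

\begin{theorem}\label{theorem:main}
Let $L$ and $\delta$ be as above, let $a\ge2$ be even, and let $p\ge11$ be prime. Suppose that:
\begin{enumerate}
\item $p$ divides neither the discriminant nor the class number of $L$.
\item $\omega^a$ has order at least $4$.
\item $p$ does not divide the numerator of $L(-2a,\delta)$.
\end{enumerate}
Put $r=\dim_{\F_p}K_{2a}(\Z)/p$. Then there are at least $2^r-1$ everywhere unramified, regular
algebraic, conjugate self-dual, cuspidal automorphic representations $\pi$ of $\GL_3(\mathbf{A}_L)$
for which $\rho_\pi$ has Hodge--Tate weights $\{-a,0,a\}$ and
$\rhobar_\pi^{\mathrm{ss}}\simeq\omega^a\oplus1\oplus\omega^{-a}$.
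\end{theorem}

For $\GL_2$, relations between class groups and the size of Eisenstein Hecke algebras go back to
Ribet~\cite{Ribet}; see also~\cite{CE,WWE}. The character $\omega^a$ is even, so it is not the ratio
of the constituents of an odd two-dimensional representation of $G_\Q$. This is why we use a unitary
group in three variables.

We produce characteristic zero points by combining a presentation of a deformation ring with a
finiteness theorem, as do B\"ockle~\cite{Bockle} and Khare--Wintenberger~\cite{KW}. Our rings are
graded, in the manner of the generalized matrix algebras of Bella\"iche--Chenevier~\cite{BC}, and
positivity of intersection numbers turns the presentation into an exponential lower bound.
The finiteness and automorphy statements have to be proved here. The theorems of~\cite{Thorne,ANT}
require conjugate self-dual residual constituents and a Steinberg place, and we have neither. (For a
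different residually reducible problem on $U(2,1)$, see~\cite{BK}.) We follow the strategy of
Skinner--Wiles~\cite{SW}, with the form of patching introduced by Pan~\cite{Pan} and adapted to
unitary groups by Newton--Thorne~\cite{NT}.

\section{Some Graded Rings}\label{sec:graded}

Let $\OL$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\varpi$ and
residue field $\F$. We enlarge $\OL$ whenever convenient. Let $\widehat S$ be a power series ring
over $\OL$ in finitely many variables, each of which is assigned a degree in $\Z$. Let $S_k$ be the set
of series all of whose monomials have degree $k$, and put $S=\bigoplus S_k$. If $\widehat R$ is the
quotient of $\widehat S$ by homogeneous elements, define $R_k$ and $R$ in the same way.
Then $R_0$ is a complete Noetherian local ring, and $R$ is of finite type over $R_0$. Put
$$Z(R)=\bigcup_{x\in R_1}\Spec R[1/x]_0 .$$
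This is the quotient by $\Gm$ of the open subset of $\Spec R$ on which $R_1$ does not vanish.
If every variable of positive degree has degree one, then $Z(R)=\Proj R_{\ge0}$ is projective
over $R_0$.

\begin{prop}\label{prop:count}
Let $r\ge1$ and $s,u\ge0$. Suppose that $\widehat R$ is presented by $r$, $s+1$, $u+1$ variables
and $r+1$, $s$, $u$ relations of degrees $1$, $-1$, $-2$ respectively, and that the relations
have no linear terms modulo $\varpi$. If $R_0$ is finite over $\OL$ and $Z(R)[1/p]$ is finite, then
$Z(R)[1/p]$ has degree at least $2^r-1$ over $\OL[1/p]$.
\end{prop}

\begin{proof}
Replace each variable of degree $-2$ by the square of a new variable of degree $-1$. This replaces
$Z(R)$ by a finite flat cover $Z$ of degree $2^{u+1}$. We now have variables $x_1,\ldots,x_r$ of
degree $1$ and $y_1,\ldots,y_m$ of degree $-1$, where $m=s+u+2$. For these variables, $Y=Z(S)$ is
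obtained from the total space of $\OL(-1)^m$ over $\PP^{r-1}_\OL$ by base change from $\OL[x_iy_j]$
to its completion $S_0$. It is regular of dimension $r+m$. The relations are sections of line
bundles on $Y$, and so define pseudo-divisors $D_1,\ldots,D_{r+m-1}$. Their common zero scheme is
$Z$, which is proper over $\OL$.

We use the intersection theory of Chapter~2 of~\cite{Fulton}. It applies by \S20.1 of~\cite{Fulton},
since $S_0$ is a quotient of a regular ring. The product $D_1\cdots D_{r+m-1}\cdot[Y]$ is a
one-cycle on $Z$. The intersection is proper on the generic fibre, so there this cycle is
$[Z[1/p]]$. Intersect it with the divisor of $\varpi$. Vertical components contribute degree zero,
and commutativity gives
$$\deg Z[1/p]=\deg\,(D_1\cdots D_{r+m-1}\cdot[Y_\F]).$$
By the projection formula, we may compute the right hand side on the blow-up $W$ of $Y_\F$ along
the zero section. There is a map $W\to\PP^{r-1}\times\PP^{m-1}$ which is an isomorphism on the
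exceptional divisor $\Theta$, and $\Theta$ has class $-(\xi+\eta)$, where $\xi$ and $\eta$ are the
hyperplane classes.

The order of a monomial along $\Theta$ is its total degree in the $y_j$. As there are no linear terms,
relations of degree $1$, $-1$, $-2$ vanish along $\Theta$ to order at least $k=1$, $2$, $2$
respectively. Write the pullback of $D_i$ as $D_i'+k_i\Theta$. The class of $D_i'$ is then
$2\xi+\eta$, $\xi+2\eta$, or $2\eta$.

These classes are globally generated. The product of an effective cycle with a section of a globally
generated line bundle is represented by an effective cycle on the zero locus of the section. Hence
$D_1'\cdots D'_{r+m-1}\cdot[W]$ has non-negative degree. All other terms in the expansion of
$\prod(D_i'+k_i\Theta)$ contain $\Theta$, and may be computed on $\Theta$. Their sum is the coefficient
of $\xi^{r-1}\eta^{m-1}$ in
$$\frac{(2\xi+\eta)^{r+1}(\xi+2\eta)^s(2\eta)^u-\xi^{r+1}(-\xi)^s(-2\xi)^u}{\xi+\eta}.$$
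Modulo $\xi^{r+1}$, this polynomial equals
$$(\xi+2\eta)^s(2\eta)^u\sum_{i=0}^r(2\xi+\eta)^i\xi^{r-i}.$$
The coefficient is thus at least $2^{s+u}\sum_{i\le r}i2^{i-1}=2^{s+u}((r-1)2^r+1)$.
Dividing by $2^{u+1}$, we find that $Z(R)[1/p]$ has degree at least $(r-1)2^{r-1}+1\ge2^r-1$.
\end{proof}

\section{Some Deformation Rings}\label{sec:def}

From now until \S\ref{sec:cor} we keep the hypotheses of Theorem~\ref{theorem:main}, and put
$\psi=\omega^a$. Let $F^+$ be a totally real field of degree $d$ in which $p$ is unramified, and let
$F=F^+L$. On inertia at $p$, the characters $\psi$, $1$, $\psi^{-1}$ are distinct, and no power of
$\psi$ equals $\omega$, because $a$ is even.

Let $\CG=\GL_3\rtimes\{1,\theta\}$, where $\theta$ acts by $g\mapsto J\,{}^tg^{-1}J$ and $J$ is the
antidiagonal matrix with non-zero entries $1$. Let $\Pi=\Pi_F$ be the Galois group over $F^+$ of the maximal
pro-$p$ extension of $F(\zeta_p)$ unramified outside $p$. Define $\rhobar:\Pi\to\CG(\F)$ by
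$$\rhobar(g)=\diag(\psi(g),1,\psi(g)^{-1})\,\theta^i\quad\text{if }\delta(g)=(-1)^i.$$
Complex conjugations are sent to $\theta$. By Schur--Zassenhaus, $\Gal(F(\zeta_p)/F^+)$ lifts to a
subgroup $\Gamma\subset\Pi$, unique up to conjugacy. When we change $F^+$ or allow more ramification,
we choose these subgroups compatibly.

An \emph{ordinary lift} of $\rhobar$ will mean a lift $\rho:\Pi\to\CG(A)$ to a complete local
$\OL$-algebra such that:
\begin{itemize}
\item $\rho|\Gamma$ is the Teichm\"uller lift of $\rhobar|\Gamma$.
\item For each $w|p$ in $F$, the group $G_{F_w}$ preserves a flag lifting the standard one.
\end{itemize}
The flag is unique, since $\psi$, $1$, $\psi^{-1}$ are distinct on $G_{F_w}$. Ordinary lifts are
therefore represented by a quotient $\widehat R=\widehat R_F$ of the framed deformation ring.
Conjugation by $\diag(\lambda^{-1},1,\lambda)$ gives an action of $\Gm$, and hence a grading as in
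\S\ref{sec:graded}. For $g\in G_F$, the matrix entry $\rho_{ij}(g)$ has degree $i-j$. Each universal flag
is obtained from the standard one by a lower unipotent matrix with homogeneous entries. Thus $\rho$ and
its flags are defined over $R$.

Write $P=R_0$. The inertial characters on the graded pieces of the flags make $P$ an algebra over
$\Lambda=\OL[[U\times U^{c=-1}]]$, where $U=1+p(\OL_F\otimes\Z_p)$. This is a power series ring in
$3d$ variables. By the trace or the irreducibility of $\rho$ we always mean that of $\rho|G_F$.

\begin{lemma}\label{lemma:traces}\leavevmode
\begin{enumerate}
\item $P$ is topologically generated over $\OL$ by traces.
\item A field-valued point of $\Spec R$ is absolutely irreducible if and only if $R_1R_{-1}$ does not
vanish there. Every reducible point of $Z(R)$ is lower triangular.
\item Let $\rho:\Pi\to\CG(\Qbar_p)$ be continuous, with $G_F$ the preimage of $\GL_3$ and with
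trace congruent to $\psi+1+\psi^{-1}$. Suppose that each $G_{F_w}$, for $w|p$, preserves a flag whose characters
reduce to $\psi,1,\psi^{-1}$ in that order. Then $\rho$ is conjugate to an ordinary lift.
\end{enumerate}
\end{lemma}

\begin{proof}
If $c\in\Gamma$ maps to $\theta$, then $\rho_{ij}(g)=\rho_{4-j,4-i}(cg^{-1}c)$. Using this, any
monomial of degree zero in the matrix entries is a product of diagonal entries and of \emph{cycles}
$\rho_{ij}(g)\rho_{ji}(g')$ or $\rho_{ij}(g)\rho_{jk}(g')\rho_{ki}(g'')$ with distinct indices. The
three diagonal idempotents lie in the image of $\OL[\Gamma\cap G_F]$. Diagonal entries and cycles are
therefore linear combinations of traces, which proves (1).

For (2), a stable subspace is spanned by basis vectors, and its orthogonal complement for $J$ is also
stable. A reducible point is thus upper triangular, lower triangular, or the direct sum of
$\langle e_2\rangle$ and $\langle e_1,e_3\rangle$. Correspondingly, all elements of positive,
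negative, or odd degree vanish. At any other point, the degrees of the non-vanishing homogeneous
elements form a monoid containing elements of both signs and one of $\pm1$. This monoid is $\Z$.

For (3), first diagonalize $\Gamma\cap G_F$. Then $\rho(c)=\diag(b,b',b)\theta$, and a diagonal
conjugation makes $b=b'=1$. By the congruence on traces, every monomial of degree zero in the
off-diagonal entries has positive valuation. Hence some element of $\Gm(\Qbar_p)$ moves all these
entries into the maximal ideal. The given flags then reduce to the standard one.
\end{proof}

We call a prime of $P$ \emph{irreducible} if it does not contain $R_1R_{-1}$. For $x\in R_1$ and
$y\in R_{-1}$ we have
\begin{equation}\label{eq:torsor}
R[1/xy]=P[1/xy][x^{\pm1}].
\end{equation}
So $Z(R)\to\Spec P$ is an isomorphism over the irreducible locus.

Let $\g=\mathfrak{gl}_3$, let $\bb$ be the upper triangular subalgebra, and let $\g_k$ be spanned by
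the elementary matrices $E_{ij}$ with $i-j=k$. For a $\Pi$-module $V$, let $H^*_c(V)$ be the
cohomology of the fibre of the map of cochain complexes
$C^\bullet(\Pi,V)\to\bigoplus_{v|p}C^\bullet(G_{F^+_v},V)$. Let $h^i_k$ be the dimension of
$H^i_c(\g_k)$ if $k>0$, and of $H^i(\Pi,\g_k)$ if $k\le0$.

\begin{lemma}\label{lemma:pres}
The ring $\widehat R$ has a presentation with $h^1_k$ variables and $h^2_k$ relations in degree $k$,
in which the relations have no linear terms modulo $\varpi$. Moreover:
$$\begin{array}{c|ccccc}
k&2&1&0&-1&-2\\ \hline
\g_k&\psi^{-2}\delta&\psi^{-1}\oplus\psi^{-1}\delta&1\oplus\delta\oplus\delta&\psi\oplus\psi\delta&\psi^2\delta\\
h^1_k-h^2_k&0&-d&2d+1&d&d
\end{array}$$
\end{lemma}

\begin{proof}
Let $\mathcal{C}$ be the fibre of $C^\bullet(\Pi,\g)\to\bigoplus_{v|p}C^\bullet(G_{F_v^+},\g/\bb)$.
Its graded pieces have cohomology of dimensions $h^i_k$. Each class in $H^1(\Pi,\g)$ has a unique
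cocycle vanishing on $\Gamma$, so the tangent space of $\widehat R$ is $H^1(\mathcal{C})$.

Given a small extension with kernel $I$, lift an ordinary $\rho$ as a continuous function, and lift
its flags arbitrarily. The failure to be a homomorphism and the failure to preserve the flags together
form a $2$-cocycle in $\mathcal{C}\otimes I$. This is a coboundary exactly when the choices can be
corrected, and the condition on $\Gamma$ can then be restored by conjugation. As usual, the dual of the
space of relations in a minimal presentation therefore injects into $H^2(\mathcal{C})$. The
construction commutes with $\Gm$ and with extension of scalars, so it respects degrees. We add zero
relations if necessary.

The middle row of the table follows from $\theta(E_{ij})=-E_{4-j,4-i}$. The cohomology of $\Pi$ is the
$\Gal(F/F^+)$-invariant part of the \'etale cohomology of $\OL_F[1/p]$ (see \S X.4 of~\cite{NSW}).
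Tate's Euler characteristic formula for $F$ and $F^+$ shows that, for each character in the table,
$h^1-h^2-h^0$ is $d$ if the character is odd and $0$ if it is even. Passing to $H_c^*$ subtracts $d$.
Finally, for $k>0$ we have $H^0_c(\g_k)=0$ and $H^3_c(\g_k)=H^0(\Pi,\g_k^*(1))^*=0$.
\end{proof}

\begin{lemma}\label{lemma:image}
Let $\rho$ be an absolutely irreducible ordinary lift to the ring of integers of a local field
$\kappa$. If $\kappa$ has characteristic zero, assume that $\rho$ has distinct Hodge--Tate weights.
Then there is a $\sigma\in G_{F(\mu_{p^\infty})}$ such that $\rho(\sigma)$ has distinct eigenvalues
and $\sigma$ fixes a non-zero vector in each non-zero $G_{F(\mu_{p^\infty})}$-submodule of
$\g\otimes\overline\kappa$.
\end{lemma}

\begin{proof}
Let $H$ be the Zariski closure of $\rho(G_F)$. By Clifford theory, $H^0$ acts by scalars, or by three
distinct characters permuted transitively by $H$, or irreducibly.

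In the first case $\kappa$ has characteristic $p$, and $\rho\otimes(\det\rho)^{-1/3}$ has finite image.
Its characteristic polynomials are then those of $\rhobar$, contradicting irreducibility. In the second
case, the permutation action factors through the cyclic group $\Gal(F(\zeta_p)/F)$. So $\rho$ is
isomorphic to its twist by a cubic character, which forces $\psi^3=1$.

Thus $H^0$ is irreducible, its derived group $H'$ is $\SL_3$ or a conjugate of $\SO_3$, and
$H\subset\Gm H'$. The closure of $\rho(G_{F(\mu_{p^\infty})})$ contains $H'$, so we may choose
$\sigma$ with distinct eigenvalues. Under $H'$, the module $\g$ is a direct sum of simple modules of
dimensions $1,8$ or $1,3,5$. Each has a non-zero vector of weight zero.
\end{proof}

\section{Patching at an Irreducible Prime}\label{sec:patch}

In this section we assume that $F/F^+$ is unramified at all finite places and split at all places above
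$p$. Let $G$ be the unitary group in three variables which is compact at infinity and quasi-split at
all finite places. The group $G(F^+)$ has no element of order $p$, since $[F(\zeta_p):F]>3$.

Let $Q$ be a finite set of places $v$ of $F^+$ which split in $F$ and have norm $q_v\equiv1\bmod p$.
Let $\Delta_Q$ be the maximal $p$-quotient of $\prod_{v\in Q}(k_v^\times)^3$. Take the tame level which is
hyperspecial outside $Q$, and which at $Q$ is the kernel of the map from the Iwahori subgroups to
$\Delta_Q$. Let $M_Q$ be the Pontryagin dual of the ordinary $p$-adic forms on $G$ of this tame level,
localized at the maximal ideal given by $\rhobar$ and the ordering $\psi,1,\psi^{-1}$ at each $w|p$.
We twist Galois representations by $\eps$ as before, and put $M=M_\emptyset$.

We use the following standard facts. See \S2 of~\cite{Geraghty} for Hida theory, \cite{Labesse} for
base change, \cite{BCsign} for the sign in (b), and \S\S3--4 of~\cite{NT} for the structure at $Q$.
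\begin{enumerate}[(a)]
\item $M_Q$ is finite free over $\Lambda[\Delta_Q]$. Its $\Delta_Q$-coinvariants are the analogous module
$M_Q^{\mathrm{Iw}}$ of Iwahori level at $Q$.
\item The $\Lambda$-algebra generated by the spherical Hecke operators at split places is reduced, and
classical points are dense in it. The Galois representation at such a point is unramified outside $pQ$,
extends to $\CG$, and has flags as in Lemma~\ref{lemma:traces}(3), with inertial characters given by
$\Lambda$.
\item The diagonal torus at $v\in Q$ acts on $M_Q$. Through local class field theory, this gives
characters $\chi_{v,1},\chi_{v,2},\chi_{v,3}$ of $G_{F_v^+}$ whose sum is the restriction of the Galois
pseudocharacter.
\item Every point of dominant algebraic weight is classical. If its Galois representation is irreducible,
it is $\rho_\pi$ for a cuspidal $\pi$. Conversely, every unramified ordinary $\pi$ with the given residual
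data contributes to $M$.
\end{enumerate}
By (b) and Lemma~\ref{lemma:traces}, the ring $P$ acts on $M$. Let $\T$ be its image, a finite
torsion-free $\Lambda$-algebra. In the same way, the analogue $P_Q$ of $P$ allowing ramification at $Q$
acts on $M_Q$ through a reduced quotient.

Let $A=\F[[t]]$ and $\kappa=\F((t))$.

\begin{lemma}\label{lemma:TW}
Let $\rho$ be an ordinary lift to $A$ which is absolutely irreducible over $\kappa$, and take $\sigma$ as
in Lemma~\ref{lemma:image}. There are constants $h$ and $C$ such that, for every $N$, there is a set
$Q_N$ of $h$ places with the following properties:
\begin{enumerate}
\item For $v\in Q_N$, we have $q_v\equiv1\bmod p^N$ and $\rho(\Frob_v)\equiv\rho(\sigma)\bmod t^N$.
\item For $m\le N$, the Selmer group of $\g_A/t^m$ with no condition at $Q_N$ and the condition
$\mathrm{im}\,H^1(F_v^+,\bb_A/t^m)$ at $v|p$ has length at most $(3d+3h)m+C$.
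\end{enumerate}
Here $\bb_A$ is the stabilizer of the flag at $v$, and classes are unramified outside $pQ_N$.
\end{lemma}

\begin{proof}
Let $F_\infty$ be the extension of $F$ cut out by $\rho$ and $\eps$. The element of order two in
$\Gamma\cap G_F$ has $\eps=-1$, and it has $\rho=1$ because $a$ is even. It is therefore central in
$\Gal(F_\infty/F)$ and acts by $-1$ on $\g_\kappa(1)$. So a cocycle $f$ representing a non-zero class in
$H^1(\Pi,\g_\kappa(1))$ is non-zero on $G_{F_\infty}$. The span of $f(G_{F_\infty})$ is a submodule, and
by Lemma~\ref{lemma:image} it is not contained in $(\sigma-1)\g_\kappa$. Hence there are
$\sigma_1,\ldots,\sigma_h\in G_{F_\infty}\sigma$ such that evaluation gives an injection
$$H^1(\Pi,\g_\kappa(1))\to\bigoplus_i\g_\kappa/(\sigma_i-1).$$
The cohomology of $\g_A(1)$ is finitely generated over $A$. The corresponding map for $\g_A(1)/t^m$
therefore has kernel of length bounded independently of $m$.

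By Chebotarev's theorem, choose $Q_N$ so that its Frobenius elements agree with the $\sigma_i$ on
$F(\mu_{p^N})$, on $\rho\bmod t^N$, and on all cocycles for $\g_A(1)/t^m$ with $m\le N$. Then the dual
Selmer group has bounded length. So does $H^0(\Pi,\g_A/t^m)$.

It remains to evaluate the local terms in the Greenberg--Wiles formula. Each real place contributes
$-3m$, and each place of $Q_N$ contributes $3m+O(1)$. A place $v|p$ contributes at most
$6[F^+_v:\Q_p]m$, since $H^2(F_v^+,\bb_A/t^m)=0$.
\end{proof}

\begin{prop}\label{prop:patch}
If $\rr\in\Spec\T$ is irreducible and contains $\varpi$, then $P_\rr\to\T_\rr$ is an isomorphism.
\end{prop}

\begin{proof}
Specializing $\rr$ within the irreducible locus, we may assume that $P/\rr$ has dimension one. Lift
$\rr$ to $\Spec R$ and rescale by $\Gm$, as in the proof of Lemma~\ref{lemma:traces}(3). After extending
scalars, we obtain an ordinary lift $\rho$ to $A$ such that $P\to A$ has kernel $\rr$. We may assume
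that the eigenvalues of $\rho(\sigma)$ lie in $A$. Take $Q_N$ as in Lemma~\ref{lemma:TW}, put
$g=3d+3h$, and fix a non-principal ultrafilter on the indices $N$. Let
$\Lambda_\infty=\Lambda[[\Z_p^{3h}]]$, with augmentation ideal $\aug$, and choose surjections
$\Z_p^{3h}\to\Delta_{Q_N}$.

\smallskip
\emph{The ring.} Let $\widehat R_N$ classify ordinary lifts unramified outside $pQ_N$, together with
residually trivial characters $\chi_{v,i}$ for $v\in Q_N$ whose sum is the trace on $G_{F_v^+}$.
Its degree zero part $P_N$ is a $\Lambda_\infty$-algebra, and it acts on $M_{Q_N}$ by (c). For large $N$, an
ordering of the eigenvalues of $\rho(\sigma)$ orders those of each $\rho(\Frob_v)$. This gives a point
$x_N:\widehat R_N\to A$.

The $\widehat R_N$ are graded quotients of a single power series ring, since their tangent spaces have
bounded dimension. So is the inverse limit $\widehat R_\infty$, over $j$, of the ultraproducts of the
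$\widehat R_N/\m^j$. Let $P_\infty$ be its degree zero part, and let $x_\infty$ be the limit of the $x_N$.

An $\OL$-derivation $\widehat R_N\to A/t^m$ at $x_N$ gives a Selmer cocycle vanishing on $\Gamma$. The
coboundaries of this kind come from $\g^\Gamma$, and form a module of length at most $m$. If the cocycle is
zero, then the derivation kills $\sum_i\chi_{v,i}(\tau)\chi_{v,i}(\Frob_v)^j$ for all $\tau$ and $j$. The
Vandermonde determinants of the $\rho(\Frob_v)$ have bounded valuation, so such derivations are killed by
a fixed power of $t$. For $m\le N$, the derivations thus form a module of length at most $(g+1)m+O(1)$.

Passing to the limit, the continuous derivations $\widehat R_\infty\to\kappa$ at $x_\infty$ form a space of
dimension at most $g+1$. By~(\ref{eq:torsor}), each continuous derivation of $P_\infty$ extends to
$\widehat R_\infty$. The Euler derivation of the grading is non-zero, and it kills $P_\infty$. So the
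corresponding space for $P_\infty$ has dimension at most $g$.

Adjoin a variable $t$, and extend the points above by $t\mapsto t$. Let $\p_N$, $\p$, $\q$ be the
kernels of the resulting surjections from $P_N[[t]]$, $P_\infty[[t]]$, $\Lambda_\infty[[t]]$ to $A$. Let
$\mathsf{P}$ and $\mathsf{S}$ be the completed local rings at $\p$ and $\q$. Then $\mathsf{S}$ is
regular of dimension $g+1$, and we have shown that $\mathsf{P}$ has embedding dimension at most $g+1$.

\smallskip
\emph{The module.} Taking limits gives a surjection from $\mathcal{P}=\prod_NP_N[[t]]$ onto
$P_\infty[[t]]$. Let $\mathfrak{P}$ be the preimage of $\p$. Writing $\prod^*$ for the ultraproduct, put
$$\mathsf{M}_k=\Big(\varprojlim_m{\prod_N}^*M_{Q_N}[[t]]/(\q^k,t^m)\Big)_{\mathfrak{P}}.$$
By (a), each ultraproduct is free over the finite ring $\Lambda_\infty[[t]]/(\q^k,t^m)$. The inverse limit
of such a system is flat, and commutes with tensoring by finite modules (Tag~0912 of~\cite{Stacks}).
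Hence $\mathsf{M}_k$ is free over $\mathsf{S}/\q^k$, and $\mathsf{M}_{k+1}/\q^k=\mathsf{M}_k$.

We claim that its rank is finite and non-zero. Let $X=\Z^{3h}$ and $W=S_3^h$. Modulo $\varpi$, the
Iwahori--Hecke algebra at $Q_N$ is $\F[X\rtimes W]$. The $W$-invariants of
$V=M^{\mathrm{Iw}}_{Q_N}\otimes_\Lambda A$ are $M\otimes_\Lambda A$. Consider the map
$$\F[X]\otimes_{\F[X]^W}V^W\to V.$$
The extension $\F[X]/\F[X]^W$ is Galois away from its discriminant. So, for some power $D$ of the
discriminant, there are $b_i,b_i'\in\F[X]$ such that $\sum_ib_iw(b_i')$ is $D$ for $w=1$ and $0$
otherwise. The map $v\mapsto\sum_ib_i\otimes\sum_ww(b_i'v)$ is inverse to the displayed map up to
multiplication by $D$.

Since $\rho(\sigma)$ has distinct eigenvalues, $D$ becomes invertible on localizing at $\mathfrak{P}$. We
may therefore compute $\mathsf{M}_1$ using the source of the displayed map. This has bounded rank over
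$A$. It also has the quotient $M\otimes_PA$, on which $P_N$ acts through $x_N$, and this quotient has
positive rank because $\rr\in\Spec\T$. The claim follows.

Being of finite length, $\mathsf{M}_k$ is killed by some power $\mathfrak{P}^j$. An element of the kernel of
$\mathcal{P}\to P_\infty[[t]]$ has components in $\p_N^j+(t^{m_N})$, where $m_N\to\infty$ along the
ultrafilter. Such an element kills $\mathsf{M}_k$, because the $\p_N$ have boundedly many generators.
Thus $\mathsf{P}$ acts on $\mathsf{M}=\varprojlim\mathsf{M}_k$, which is non-zero and finite free over
$\mathsf{S}$. Its depth is $g+1$. It follows that $\mathsf{P}$ is regular of dimension $g+1$, and by
Auslander--Buchsbaum that $\mathsf{M}$ is free over $\mathsf{P}$.

\smallskip
\emph{Removing the auxiliary primes.} Let $f\in\ker(P\to\T)$, and lift it to $f_N\in P_{Q_N}$. Put
$$D_N=\prod_{v\in Q_N}\prod_{i\ne j}\big(\chi_{v,i}(\Frob_v)-q_v\chi_{v,j}(\Frob_v)\big).$$
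This is symmetric in the eigenvalues, so it comes from $P_{Q_N}$. A classical form of Iwahori level is either
unramified at $Q_N$, in which case $f_N$ kills it, or it is killed by $D_N$. By (b), the element $D_Nf_N$ kills
$M_{Q_N}^{\mathrm{Iw}}$. As $(D_N)\notin\mathfrak{P}$, the limit of the $f_N$ kills $\mathsf{M}/\aug$, and
so lies in $\aug\mathsf{P}$.

On the other hand, $P_N/\aug$ maps to the finite free $P$-algebra $P'_N$ obtained by ordering the
Frobenius eigenvalues at $Q_N$, and $f_N$ maps to $f$. In the limit we get a map
$P_\infty/\aug\to P'_\infty$ to a finite free $P$-algebra, through which $x_\infty$ factors. Hence $f$
vanishes in the completed local ring of $P'_\infty[[t]]$ at $x_\infty$. That ring is faithfully flat over
$P_\rr$, so $f=0$ in $P_\rr$.
\end{proof}

\section{Proof of Theorem~\ref{theorem:main}}

We may assume that $r\ge1$.

\subsection{The deformation ring over $\Q$}
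We first take $F^+=\Q$. A class in $H^1_c(\g_2)$ is a homomorphism from the
$\psi^{-2}\delta$-part of the class group of $L(\zeta_p)$. By Stickelberger's theorem, that part is killed by
$B_{1,\psi^2\delta}$, and $B_{1,\psi^2\delta}\equiv-L(-2a,\delta)\bmod p$ by the Kummer congruences (see
Chapters~5 and~6 of~\cite{Washington}). Thus $h^1_2=h^2_2=0$.

By Poitou--Tate duality and~(\ref{eq:QL}), the space $H^1_c(\psi^{-1})$ has dimension $r$. So
$r':=h^1_1\ge r$. Since $p$ does not divide the class number of $L$, the space $H^1(\Pi,\g_0)$ injects
into the three-dimensional tangent space of $\Lambda$. Lemma~\ref{lemma:pres} then shows that $h^1_0=3$
and $h^2_0=0$, and that the variables of degree zero may be taken to be those of $\Lambda$.

Let $R^a$ be the quotient of $R_L$ on which the inertial characters are $\eps^a,1,\eps^{-a}$. It has a
presentation as in Proposition~\ref{prop:count}, with $r'$ variables of degree one. Put $P^a=R^a_0$ and
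$Z=Z(R^a)$. Then $Z$ is projective over $P^a$, with closed fibre $\PP^{r'-1}$. We must show that $P^a$ is
finite over $\OL$, and that $Z[1/p]$ is finite and reduced, with automorphic points.

\subsection{An auxiliary automorphic point}\label{sec:seed}
The lower triangular Lie algebra $\g_1\oplus\g_2$ is the Heisenberg algebra
$\psi^{-1}\oplus\psi^{-1}\delta\oplus\psi^{-2}\delta$. We write $(b^+,b^-,e)$ for a lower triangular
homomorphism $\exp(b^++b^-+e)\rhobar$. Fix a cocycle $b^+$ representing a non-zero class in
$H^1_c(\psi^{-1})$. Then $(b^+,0,0)$ is a point of the closed fibre of $Z$.

Choose a prime $\ell$ which splits completely in the extension of $L(\zeta_p)$ cut out by $b^+$, and a
Dirichlet character $\chi$ of conductor $\ell$ and order $p$. Then
$$L(-a,\delta\chi)\equiv(1-\delta(\ell)\ell^a)L(-a,\delta)\equiv0\pmod\varpi .$$
The Eisenstein series of weight $a+1$ attached to $1$ and $\delta\chi$ is therefore cuspidal modulo
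$\varpi$. By the lemmas of Carayol (see \S1 of~\cite{Edixhoven}) and Deligne--Serre, it is congruent to a
cuspidal eigenform $f$ of character $\delta\chi$, whose level is the conductor of $\delta\chi$. The form $f$
is new and ordinary at $p$, and inertia at the primes of its level acts through $\delta\chi\oplus1$. It is
not CM, because $\psi^2\ne1$.

By Ribet's lemma~\cite{Ribet}, $\rho_f$ has a lattice whose reduction is non-split and lower triangular, with
diagonal $(\psi\delta,1)$. This reduction is split at $p$, because $f$ is ordinary. Let $b^-$ be the
resulting cocycle, which takes values in $\psi^{-1}\delta$ and may be ramified at $\ell$.

Let $\theta'=\diag(-1,1,-1)\theta$, and regard $\ad^0\rho_f$ as valued in the group $\SO_3$ centralizing
$\theta'$. Define $\rho_0(g)=\ad^0\rho_f(g)\,\theta'^{\,i}$ if $\delta(g)=(-1)^i$. In a suitable basis,
$\rho_0$ is the Teichm\"uller lift on $\Gamma$, and its reduction is $(0,b^-,0)$.

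We claim that there is a homomorphism $(b^+,b^-,e)$ which is split at $p$ and, over $L$, unramified outside
$p\ell$. The obstruction lies in the group $H^2_c(\g_2)$ formed with ramification allowed at $\ell$. Since
$h^2_2=0$, the localization sequence shows that this group injects into $H^2(\Q_\ell,\g_2)$. The local
obstruction vanishes because $b^+$ is trivial at $\ell$. This proves the claim.

Composing with endomorphisms of the Heisenberg algebra, we obtain a family
\begin{equation}\label{eq:line}
(\lambda b^+,\mu b^-,\lambda\mu e),\qquad[\lambda:\mu]\in\PP^1,
\end{equation}
of homomorphisms split at $p$. It joins $(b^+,0,0)$ to $(0,b^-,0)$.

\subsection{Base change and connectedness}
Choose an imaginary quadratic field $L'$ in which $p$ splits, with discriminant prime to that of $L$. Let
$F^+$ be the compositum of $(LL')^+$, the field cut out by $\chi$, and a layer of the cyclotomic
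$\Z_2$-extension of $\Q$. Then $F$ is abelian over $\Q$ and satisfies the hypotheses of \S\ref{sec:patch}.

The number $\nu$ of variables of positive degree in $R=R_F$ is at most three times the $p$-rank of the class
group of $F(\zeta_p)$. By Washington's theorem (Chapter~16 of~\cite{Washington}), it stays bounded as the
layer grows. We take the layer so large that $d>\nu+3$.

Put $\CZ=Z(R)$. Restriction to $G_{F^+}$ is injective on $H^1(G_\Q,\g_1)$. So $R_1$ does not vanish on the
closed fibre of $Z$, and by properness restriction defines a morphism $Z\to\CZ$. Over $F$, both $\rho_0$ and
the family~(\ref{eq:line}) are unramified at $\ell$; for the latter, note that inertia has image of order
dividing $p$. Viewed over $\F[[\lambda,\mu]]$, the family is an ordinary lift, and so it defines a morphism
$\PP^1\to\CZ$. Let $B$ be the union of its image and the image of the closed fibre of $Z$. This is a
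connected subset of the closed fibre of $\CZ$.

Call an irreducible component of $\CZ$ \emph{automorphic} if it maps into $\Spec\T$.

\begin{lemma}\label{lemma:connected}
Every irreducible component of $\CZ$ meeting $B$ is automorphic.
\end{lemma}

\begin{proof}
On the reducible locus of $\CZ$ all cycles vanish. The quotient of $P$ by the cycles is generated by the
values of the two characters $\rho_{11}$ and $\rho_{22}$ of $G_F$. Leopoldt's conjecture holds for the abelian
field $F$, so this quotient has dimension at most $2(d+1)$ modulo $\varpi$. The closed fibre of $\CZ$ has
dimension at most $\nu$. Hence, at any closed point $z\in B$, the reducible locus of $\CZ_\F$ has local
dimension at most $2d+2+\nu<3d-1$.

It follows that a closed subset of $\CZ$ of local dimension at least $3d$ at $z$ contains an irreducible
point of characteristic $p$. If the subset maps into $\Spec\T$, then every component through that point is
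automorphic, by Proposition~\ref{prop:patch}.

By Lemma~\ref{lemma:pres}, the completed local ring of $\CZ$ at $z$ is, for some $k$, the quotient of a regular
local ring of dimension $3d+1+k$ by $k$ elements. Grothendieck's connectedness theorem (Expos\'e~XIII,
Th\'eor\`eme~2.1 of~\cite{SGA2}) now applies. However the components through $z$ are divided into two
non-empty classes, the two unions meet in dimension at least $3d$. By the previous paragraph, either all
components through $z$ are automorphic or none is. Each alternative is a closed condition on $z$. As $B$ is
connected, the same alternative holds throughout $B$.

By~\cite{GJ}, cyclic base change, and (d), the representation $\rho_0|G_F$ gives an irreducible point of
$\Spec\T$. This lies on a component of $\Spec\T$ of dimension $3d+1$. The strict transform of that component in
$\CZ$ contains $(0,b^-,0)\in B$, and has local dimension $3d+1$ there by the dimension formula. Any component
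of $\CZ$ containing the strict transform is therefore automorphic.
\end{proof}

\subsection{Finiteness and automorphy}
The map $P\to P^a$ is finite (compare Lemma~1.2.3 of~\cite{BLGGT}). Indeed, at a prime of $P^a$ above the
maximal ideal of $P$, all eigenvalues of $\rho$ are roots of unity. The traces are then constant, and the prime
is maximal by Lemma~\ref{lemma:traces}(1). Finiteness follows by Nakayama's lemma.

Let $\rr$ be a prime of $P^a$. Suppose first that $\rr$ is not irreducible. All variables of positive degree have
degree one, so a point above $\rr$ is upper or lower triangular. Its diagonal characters are
$\eps^a,1,\eps^{-a}$, because $p$ does not divide the class number of $L$. Hence $P^a/\rr$ is a quotient
of $\OL$.

Suppose next that $\rr$ is irreducible. Then it is a point of $Z$, and specializes into the closed fibre. By
Lemma~\ref{lemma:connected}, the map $P\to P^a/\rr$ factors through $\T\otimes_\Lambda\OL$. So $P^a/\rr$ is
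again finite over $\OL$. We conclude that $P^a$ is finite over $\OL$.

Now let $\rho$ be a $\Qbar_p$-point of $Z$. If $\rho$ were reducible, it would be lower triangular with
$\rho_{21}\ne0$, and split at $p$. This would give a non-zero class in $H^1(\OL_L[1/p],\Qbar_p(-a))$ that is
trivial at $p$. The space of such classes is dual to a subspace of $H^2(\OL_L[1/p],\Qbar_p(a+1))$, which
vanishes by~\cite{Soule}. So $\rho$ is irreducible. Hence $Z[1/p]$ is an open subscheme of $\Spec P^a[1/p]$,
and is finite.

The restriction $\rho|G_F$ is semisimple and has $\rho_{21}\ne0$, so it too is irreducible. It gives a point of
$\Spec\T$ of dominant algebraic weight, and is automorphic by (d). By solvable descent (Lemma~2.2.2
of~\cite{BLGGT}), we have $\rho|G_L\simeq\rho_\pi$ for a cuspidal $\pi$ over $L$. Being ordinary, $\rho$ is
semistable at $p$. Its slopes are $-a,0,a$ with $a\ge2$, so the monodromy operator is zero and $\rho$ is
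crystalline. By local--global compatibility~\cite{Caraiani}, $\pi$ is everywhere unramified. Distinct points
give distinct $\pi$, by Lemma~\ref{lemma:traces}(1).

Finally, a tangent vector to $Z[1/p]$ at $\rho$ gives a first order deformation, which is crystalline at $p$ by
the same argument. It thus defines a class in $H^1_f(\Q,\ad\rho)$. Theorem~A of~\cite{NT} states that this
group vanishes if $\rho(G_{L(\mu_{p^\infty})})$ is enormous, and this condition is supplied by
Lemma~\ref{lemma:image}. The deformation therefore has constant trace, and the tangent vector is zero. So
$Z[1/p]$ is reduced. By Proposition~\ref{prop:count}, it has at least $2^{r'}-1\ge2^r-1$ geometric points.
\qed

\begin{remark}\label{remark:hyp}
The hypothesis on $L(-2a,\delta)$ was used only to get $h^1_2=h^2_2=0$ over $\Q$. Without it, $Z$ need not be proper.
Its natural compactification can contain direct sums of a character and a two-dimensional representation.
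Over $F$, such sums can fill out components of full dimension, and the proof of Lemma~\ref{lemma:connected}
does not pass through them.
\end{remark}

\section{Consequences for $K$-groups}\label{sec:cor}

\subsection{Proof of Theorem~\ref{theorem:one}}
Put $a=2n$ and $r=\dim K_{4n}(\Z)/p$. We have $r=0$ for $p=2$, and $r$ is periodic in $n$ for each odd $p$.
After enlarging $C_L$, we may therefore assume that $p\ge11$ and that $p$ satisfies condition (1) of
Theorem~\ref{theorem:main}.

Suppose that $\omega^a$ has order at most $3$. By duality, $p^r$ divides the class number of the field cut out
by $\omega^a$. This field has degree at most $3$ and discriminant at most $p^2$. Its class number is thus
$O(p^2)$, and $r=O(1)$.

Otherwise, Theorem~\ref{theorem:main} gives at least $2^r-1$ cuspidal representations of level one. Each
contributes to the cohomology of the locally symmetric space for $\GL_3/L$, at any fixed neat level, with
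coefficients in $V\otimes\overline V$. Here $V$ has highest weight $(a-1,0,1-a)$ and dimension $a^3$. This
space has the homotopy type of a finite complex, with (say) $c_L$ cells. Hence
$$2^r-1\le c_L\,a^6=64\,c_L\,n^6,$$
which gives the stated bound.

\subsection{Proof of Corollary~\ref{corr:gen}}
The minimal number of generators of a finite abelian group is the largest of its $p$-ranks. If $p\nmid g_n$,
then Theorem~\ref{theorem:one} applies to $p$ for at least one of the characters $\delta_i$.

\end{document}
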